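# Exact asymptotics for Gaussian persistence probabilities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be a continuous centered stationary Gaussian process whose covariance $K$ has positive integral and decays slightly faster than $t^{-2}$. We prove that the probability that $Z$ stays above a given level on $[0,T]$ is asymptotic to $Ce^{-\theta T}$. No sign, smoothness or Markov assumption is needed, and the decay condition is sharp. We deduce that fractional Brownian motion has persistence probability $(C_H+o(1))T^{H-1}$ for every $H\in(0,1)$, and we construct the fractional Brownian meander.

## 1. Introduction

Let $(Z_t)_{t\in\mathbb R}$ be a centered stationary Gaussian process with continuous paths and covariance $K(t)=\mathbb E Z_0Z_t$. The one-sided barrier problem of Rice and Slepian asks for the behaviour of
$$p_\ell(T)=\mathbb P(Z_t\ge \ell\text{ for all }t\in[0,T]),\qquad T\to\infty .$$
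Slepian [12] conjectured exponential decay for a wide class of covariances.

### Previous results

**Stationary processes.** The general results are logarithmic: $p_\ell(T)=e^{-\theta T+o(T)}$. For $K\ge0$ this follows from Slepian's inequality and subadditivity; see Dembo and Mukherjee [4]. Feldheim, Feldheim and Mukherjee [5] proved it for sign-changing $K$ with positive spectral density at the origin.

To my knowledge, the sharp form $p_\ell(T)\sim Ce^{-\theta T}$ was known only in cases with a Markovian or exactly solvable structure. One such case is $K(t)=\operatorname{sech}(t/2)$, treated with Fredholm Pfaffians by FitzGerald, Tribe and Zaboronski [7]. Feng and Muirhead [6, §1.1] recently raised the problem of such asymptotics for smooth processes, suggested that they might hold when $K(t)\sim t^{-\alpha}$ with $\alpha>1$, and described the problem as very challenging.

**Fractional Brownian motion.** Let $P_H(T)=\mathbb P(B^H\ge-1\text{ on }[0,T])$. Molchan [10] proved $P_H(T)=T^{H-1+o(1)}$. For $H<1/2$, Mönch [11] recently proved $P_H(T)\sim C_HT^{H-1}$ and constructed two-sided hard-wall limit laws, using a total positivity property available in that range. For $H>1/2$ even the order of magnitude was unknown. The best bounds, due to Aurzada, Guillotin-Plantard and Pène [2], are
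$$c\,T^{H-1}(\log T)^{-1/(2H)}\le P_H(T)\le C\,T^{H-1}.$$
Aurzada, Buck and Kilian [1] posed the problem of the limit of $B^H$ conditioned on the persistence event, and solved a penalized version of it.

### New results

Put $\kappa_n=\sup_{|t-n|\le1}|K(t)|$ for $n\in\mathbb Z$. We use two hypotheses.

- **(H0)** $\sum_n\kappa_n<\infty$ and $\int_{\mathbb R}K>0$.
- **(H1)** (H0) holds and $\sum_n|n|\kappa_n<\infty$.

**Theorem 1.** Assume (H1). For every $\ell\in\mathbb R$ there are $C_\ell,\theta_\ell\in(0,\infty)$ such that
$$p_\ell(T)=(C_\ell+o(1))\,e^{-\theta_\ell T}.$$

**Theorem 2.** Assume (H0). Suppose that $K(t)\ge k(|t|)$, where $k\ge0$ is nonincreasing and $\int_0^\infty tk(t)\,dt=\infty$. Then $p_\ell(2T)/p_\ell(T)^2\to\infty$ for every $\ell\ge0$. In particular, $p_\ell(T)$ is not comparable to $e^{-\theta T}$ for any $\theta$.

Thus, if $K\not\equiv0$ is integrable and nonincreasing on $[0,\infty)$, then $p_0(T)\sim Ce^{-\theta T}$ **if and only if** $\int_0^\infty tK(t)\,dt<\infty$. For $K(t)=(1+t^2)^{-\alpha/2}$ the sharp form holds when $\alpha>2$ and fails when $1<\alpha\le2$.

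**Theorem 3.** Let $(B_t)_{t\ge0}$ be a continuous centered Gaussian process that is self-similar with index $H>0$. Suppose that $Z_t=e^{-Ht}B_{e^t}$ satisfies (H1). Let $E_T=\{B\ge-1\text{ on }[0,T]\}$. As $T\to\infty$:

1. $\mathbb P(E_T)\sim C\,T^{-\theta_0}$ for some $C\in(0,\infty)$.
2. The law of $B$ given $E_T$ converges weakly in $C[0,\infty)$.
3. The law of $(T^{-H}B_{Ts})_{s\in[0,1]}$ given $E_T$ converges weakly in $C[0,1]$. The limit process is almost surely positive on $(0,1]$.

The hypothesis holds for fractional Brownian motion, so $P_H(T)\sim C_HT^{H-1}$ **for every** $H\in(0,1)$. It also holds for integrated fractional Brownian motion and for Riemann–Liouville processes.

Combining Theorem 1 with [6] gives the Gumbel law that motivated the question there.

**Corollary 4.** Let $Z$ be $C^2$-smooth. Suppose either that $K$ decays faster than every power and $\int K>0$, or that $K>0$, $\sup|K'|/K<\infty$ and $K(t)\sim t^{-\alpha}$ with $\alpha>2$. Let $\mathcal L_R$ be the longest gap between successive zeros of $Z$ that starts in $[0,R]$. Then $\theta_0\mathcal L_R-\log(2C_0\theta_0R)$ converges in law to the standard Gumbel distribution.

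We do not compute the constants or give a rate of convergence.

### The method

Parts of our proof resemble the way Friz, Gess, Gulisashvili and Riedel [8] control covariances of Gaussian rough paths. Their argument has two steps.

- If a mixed second derivative has one sign off the diagonal, a sum of absolute values collapses to a single signed quantity [8, Theorem 2.2].
- Absolute row sums of the covariance control its quadratic form, and so give an embedding of the Cameron–Martin space [8, Theorem 1.1].

An analogue of the first step applies to the mixed derivatives of the *survival probability* with respect to the heights of the barrier (Lemma 7). An analogue of the second applies at large scales instead of small ones (inequality (3) and Lemma 5). Together they show that the influence of the barrier outside a window is square-summable over the window, uniformly in its length. A long window therefore contains a point that barely feels the outside. Cutting at that point gives a substitute for the Markov property, Theorem 9.

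## 2. Preliminaries

We assume (H0) throughout and fix $L\ge0$. Constants $C,c>0$ may change from line to line. In Sections 2–5 they depend only on $K$ and $L$. Put $I_n=[n,n+1)$, so that $|K(s-t)|\le\kappa_{i-j}$ for $s\in I_i$ and $t\in I_j$.

### Standard inequalities

Let $\omega$ be a standard Gaussian vector in $\mathbb R^d$, let $w\ge0$ be log-concave with $0<\mathbb Ew<\infty$, and put $\mu(G)=\mathbb E[Gw]/\mathbb Ew$.

- **Brascamp–Lieb** [3]: $\operatorname{Var}_\mu G\le\mu(|\nabla G|^2)$. If $G$ is 1-Lipschitz and $\mu(G)=0$, applying this to $G$ and $G^2$ gives $\mu(G^2)\le1$ and $\mu(G^4)\le5$.
- **Hargé** [9]: $\mu\big(f(\omega-\mu(\omega))\big)\le\mathbb Ef(\omega)$ for every convex $f$.
- **Prékopa** (see [3]): marginals of log-concave functions are log-concave.

We also use the row-sum inequality from the proof of [8, Theorem 1.1]. For a symmetric array $(M_{ij})$, the bound $2|c_ic_j|\le c_i^2+c_j^2$ gives
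$$\sum_{i,j}|M_{ij}c_ic_j|\le\sum_ic_i^2\sum_j|M_{ij}|.\tag{1}$$

### Positive Cameron–Martin functions

The Fourier transform $\hat K$ is continuous, and so is positive on some interval $[-\delta,\delta]$. Fix an even Schwartz function $g>0$ with $g\ge1$ on $[-1,1]$ and $\operatorname{supp}\hat g\subset[-\delta,\delta]$. To obtain one, square a nonzero real even Schwartz function with Fourier support in $[-\delta/2,\delta/2]$, convolve with a Gaussian, and multiply by a constant.

By Wiener's lemma, $1/\hat K$ agrees on $[-\delta,\delta]$ with the Fourier transform of an integrable function. Hence $g=K*\psi$ for a real even $\psi\in L^1$. For $n\in\mathbb Z$ put
$$Y_n=\int\psi(t-n)Z_t\,dt,\qquad g_n=g(\cdot-n),\qquad q=\operatorname{Var}Y_0 .$$
Then
$$\operatorname{Cov}(Y_n,Z_t)=g_n(t)\ge\mathbf 1_{I_n}(t).\tag{2}$$
The covariances $\operatorname{Cov}(Y_n,Y_m)=(\psi*g)(n-m)$ have bounded absolute row sums. By (1),
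$$\operatorname{Var}\Big(\sum_nc_nY_n\Big)\le C\sum_nc_n^2.\tag{3}$$

### Barriers

A *barrier* is a function $b:\mathbb R\to[-\infty,L]$. Its support is $\{b>-\infty\}$, and $b$ is called *finite* if its support is a finite set. The restriction $b|_J$ equals $b$ on $J$ and $-\infty$ elsewhere. Write
$$A_b=\{Z_t\ge b(t)\ \forall t\},\qquad\pi(b)=\mathbb P(A_b),\qquad\Phi(b)=\log\pi(b),\qquad\mathbb E_b=\mathbb E[\,\cdot\mid A_b].$$

*Approximation.* In the separable space $C(\mathbb R)$, the complement of $A_b$ is the union of the open sets $\{z:z(t)<b(t)\}$, and countably many of them suffice. So there are finite sets $J_k$ with $A_{b|_{J_k}}\downarrow A_b$. The same sets can be used for any finite collection of barriers.

*Positivity.* For $x\in\mathbb Z$ and $\lambda\ge0$, the Cameron–Martin formula gives
$$\pi(b-\lambda g_x)=\mathbb E\big[e^{\lambda Y_x-\lambda^2q/2};A_b\big].\tag{4}$$
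Suppose that $\pi(b)>0$ and that $b'=b$ outside a bounded set. Since $g>0$, we have $\pi(b'-\lambda g_0)>0$ for large $\lambda$, and so $\pi(b')>0$ by (4). In particular, every barrier with bounded support has positive probability.

## 3. The force exerted by a barrier

We work with two correlated copies of $Z$ and with softened barriers. Let $Z,Z^1,Z^2$ be independent copies, with associated variables $Y_n,Y_n^1,Y_n^2$. For $r\in[0,1]$ put
$$X^\sigma=\sqrt r\,Z+\sqrt{1-r}\,Z^\sigma\quad(\sigma=1,2),\qquad U_n=\frac{Y_n+Y_n^1+Y_n^2}{\sqrt r+\sqrt{1-r}}.$$
Each $X^\sigma$ has the law of $Z$, and $\operatorname{Cov}(X^1_s,X^2_t)=rK(s-t)$. Also $\operatorname{Cov}(U_n,X^\sigma_t)=g_n(t)$, and the $U_n$ satisfy (3) uniformly in $r$.

Let $b^1,b^2$ be finite barriers with supports $S^1,S^2$, not both empty. Let $S$ be the set of pairs $\alpha=(\sigma,t)$ with $t\in S^\sigma$. Write $t_\alpha=t$, $X_\alpha=X_t^\sigma$ and $b_\alpha=b^\sigma(t)$, and let $S(n)=\{\alpha:t_\alpha\in I_n\}$.

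Let $\mathcal N$ be the standard normal distribution function. For $0<\eta\le1/|S|$ define
$$w=\prod_{\alpha\in S}\mathcal N\Big(\frac{X_\alpha-b_\alpha}{\eta}\Big),\qquad\mu(G)=\frac{\mathbb E[Gw]}{\mathbb Ew},\qquad F_\alpha=F_t^\sigma=\frac{\partial\log w}{\partial X_\alpha}.$$
The weight $w$ is log-concave. As $\eta\to0$ it tends almost surely to the indicator of $\{X_\alpha\ge b_\alpha\ \forall\alpha\}$. The *force* $F_\alpha$ is a positive smooth Lipschitz function of $X_\alpha$ alone. Put
$$F^\sigma(n)=\sum_{t\in S^\sigma\cap I_n}F_t^\sigma,\qquad\nu_\alpha=\mu(F_\alpha),\qquad v_n=\sum_{\alpha\in S(n)}\nu_\alpha .$$

Each computation below involves finitely many jointly Gaussian variables. We represent them as linear functions of a standard Gaussian vector $\omega$; gradients and Lipschitz constants refer to $\omega$. For $U=\langle u,\omega\rangle$, let $D_U$ be the derivative in direction $u$. For smooth $Q$ with $Q$ and $\nabla Q$ of polynomial growth, Gaussian integration by parts gives
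$$\sum_\alpha\operatorname{Cov}(U,X_\alpha)\,\mu(QF_\alpha)=\mu(UQ-D_UQ).\tag{5}$$
In particular,
$$\mu(U)=\sum_\alpha\operatorname{Cov}(U,X_\alpha)\,\nu_\alpha.\tag{6}$$

**Lemma 5.** We have $v_n\le C$, uniformly in $n,r,\eta,b^1,b^2$.

*Proof.* Put $\Gamma_{\alpha\beta}=\operatorname{Cov}(X_\alpha,X_\beta)$ and $m_\alpha=\mu(X_\alpha)=\sum_\beta\Gamma_{\alpha\beta}\nu_\beta$.

*Step 1: a local energy bound.* Let $\tilde X_\alpha=X_\alpha+\eta\xi_\alpha$, where the $\xi_\alpha$ are new independent standard normal variables. For $b\in\mathbb R^S$ put
$$\Psi(b)=\log\mathbb Ew=\log\mathbb P(\tilde X\ge b).$$
This function is concave by Prékopa's theorem, and $\partial_\alpha\Psi=-\nu_\alpha$. Since $\mathbb E[\xi;\xi\ge-y]=\mathcal N'(y)$,
$$\tilde m_\alpha:=\mathbb E[\tilde X_\alpha\mid\tilde X\ge b]=m_\alpha+\eta^2\nu_\alpha\ge m_\alpha.\tag{7}$$
Hargé's inequality gives
$$\mathbb E\Big[\max_{\alpha\in S(n)}|\tilde X_\alpha-\tilde m_\alpha|\ \Big|\ \tilde X\ge b\Big]\le2\,\mathbb E\sup_{[0,1]}|Z|+1=:c_*/2 .$$
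Let $\tilde b_\alpha=\tilde m_\alpha-c_*$ on $S(n)$ and $\tilde b_\alpha=b_\alpha$ elsewhere. By Markov's inequality, $\Psi(\tilde b)\ge\Psi(b)-\log2$. By concavity,
$$\Psi(\tilde b)\le\Psi(b)-\sum_{\alpha\in S(n)}\nu_\alpha(\tilde b_\alpha-b_\alpha).$$
Using $b_\alpha\le L$ and (7), we obtain
$$\sum_{\alpha\in S(n)}\nu_\alpha m_\alpha\le(c_*+L)v_n+\log2.\tag{8}$$

*Step 2: localization.* Fix an integer $N\ge1$. Choose $n_0$ to maximize $\sum_{|n-n_0|\le N}v_n^2$, and call the maximum $\Theta$. Put
$$\chi_n=\min\{1,(2-|n-n_0|/N)_+\},$$
write $\chi_\alpha=\chi_n$ for $\alpha\in S(n)$, and let $V=\sum_\alpha\chi_\alpha\nu_\alpha X_\alpha$.

For $U=\sum_n\chi_nv_nU_n$, (2) and (3) give
$$\operatorname{Cov}(U,V)\ge\sum_n\chi_n^2v_n^2,\qquad\operatorname{Var}U\le C\sum_n\chi_n^2v_n^2 .$$
By Cauchy–Schwarz, $\operatorname{Var}V\ge c\,\Theta$, with $c$ independent of $N$. On the other hand,
$$\operatorname{Var}V=\sum_\alpha\chi_\alpha^2\nu_\alpha m_\alpha-\frac12\sum_{\alpha,\beta}(\chi_\alpha-\chi_\beta)^2\Gamma_{\alpha\beta}\nu_\alpha\nu_\beta .$$

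The support of $\chi$ is covered by two windows of $2N+1$ integers. So by (8) the first sum is at most $C(\sqrt{N\Theta}+N)$. By (1), the absolute value of the second sum is at most
$$\sum_{i,j}(\chi_i-\chi_j)^2\kappa_{i-j}v_iv_j\le\sum_k\kappa_k\sum_iv_i^2(\chi_i-\chi_{i+k})^2\le4\varepsilon_N\Theta,$$
where $\varepsilon_N=\sum_k\kappa_k\min(1,k^2/N^2)$. Here we used that, for each $k$, the indices $i$ that contribute lie in four windows. Therefore
$$c\,\Theta\le C(\sqrt{N\Theta}+N)+2\varepsilon_N\Theta .$$
Since $\varepsilon_N\to0$, we can fix $N$ with $2\varepsilon_N\le c/2$. This bounds $\Theta$, and hence every $v_n$. ∎

**Lemma 6.**

(i) If the barriers $b,b'$ have the same support $J$, then $\pi(b')\ge e^{-C\|b-b'\|}\pi(b)$, where $\|f\|=\sum_n\sup_{I_n\cap J}|f|$ and empty suprema are zero.

(ii) If $\pi(b)>0$, then $\mathbb E_b\sup_{I_n}|Z|\le C$. The laws of $Z$ given $A_b$, over all such $b$, form a tight family in $C(\mathbb R)$.

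(iii) If $b$ is finite and $\lambda\ge0$, then $e^{-C\lambda}\le\mathbb E_be^{\lambda Y_x}\le e^{C\lambda+\lambda^2q/2}$.

*Proof.* By approximation it suffices to prove uniform bounds for finite barriers. Take $r=1$, $b^1=b$ and $S^2=\emptyset$. We prove the bounds for the softened barrier and let $\eta\to0$.

For (i), integrate $\partial_\alpha\Psi=-\nu_\alpha$ along the segment from $b$ to $b'$ and use Lemma 5.

For (ii), let $m(t)=\mu(Z_t)=\sum_\alpha K(t-t_\alpha)\nu_\alpha$. Lemma 5 gives $|m|\le C$. If $\varpi$ is the modulus of continuity of $K$, then for $s,t\in[n,n+1]$,
$$|m(s)-m(t)|\le C\sum_k\min\{2\kappa_k,\varpi(|s-t|)\}.$$
This tends to zero with $|s-t|$. Hargé's inequality, applied on finite sets of times, shows that on $[n,n+1]$ the expected supremum norm and the expected modulus of continuity of $Z-m$ under $\mu$ are at most those of $Z$ under $\mathbb P$. This proves (ii).

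For (iii), (6) and Lemma 5 give $|\mu(Y_x)|\le C$. Apply Jensen's inequality for the lower bound and Hargé's for the upper bound. ∎

The quantities $\mu(F^1_sF^2_t)$ are the off-diagonal mixed derivatives of $\mathbb Ew$ in the barrier heights, divided by $\mathbb Ew$. They are all positive. We can therefore bound a block of them by testing against a single positive function, however many points the block contains.

**Lemma 7.** Let $r<1$, and let $G$ be smooth and 1-Lipschitz with $\mu(G)=0$. Then for all $i,j$,
$$\mu\big((1+|G|)\,F^1(i)F^2(j)\big)\le C(1-r)^{-1/2}.$$

*Proof.* By (6) and Lemma 5, the variables $U_j$ and $Y_i^1$ have bounded means under $\mu$. By Brascamp–Lieb, they and $G$ have bounded fourth moments.

Apply (5) with $U=Y_i^1$ and $Q=\sqrt{1+G^2}\,F^2(j)$. We have
$$\operatorname{Cov}(Y_i^1,X^1_t)=\sqrt{1-r}\,g_i(t),\qquad\operatorname{Cov}(Y_i^1,X_t^2)=0.$$
In particular $D_UF^2(j)=0$. By (2) and the positivity of the forces,
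$$\sqrt{1-r}\;\mu\big(\sqrt{1+G^2}\,F^1(i)F^2(j)\big)\le\mu\Big(\big(Y_i^1\sqrt{1+G^2}-D_U\sqrt{1+G^2}\big)F^2(j)\Big).$$
The right side is at most $C\mu(Q'F^2(j))$, where $Q'=1+G^2+(Y_i^1)^2$. Now apply (5) with $U=U_j$ and use positivity again:
$$\mu(Q'F^2(j))\le\mu(U_jQ'-D_{U_j}Q')\le C.\qquad∎$$

## 4. Decoupling

**Proposition 8.**

(a) Let $b^1,b^2$ be finite barriers, and let $J^\sigma=\{n:I_n\cap S^\sigma\ne\emptyset\}$. Then
$$|\Phi(b^1\vee b^2)-\Phi(b^1)-\Phi(b^2)|\le C\sum_{i\in J^1,\,j\in J^2}\kappa_{i-j}.$$

(b) Assume (H1). Let $b$ be a finite barrier, let $\Lambda=[n_1,n_2)$ have integer endpoints, and let $f:\mathbb R\to\mathbb R$ be 1-Lipschitz. Then
$$\sum_{x\in\Lambda\cap\mathbb Z}\big|\mathbb E_bf(Y_x)-\mathbb E_{b|_\Lambda}f(Y_x)\big|^2\le C.$$

*Proof.* We use the Gaussian interpolation formula that underlies Slepian's inequality: for a centered Gaussian vector with covariance $\Sigma(r)$ and a function $u$ with polynomially bounded derivatives up to order two,
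$$\frac d{dr}\mathbb Eu=\frac12\sum_{i,j}\Sigma'_{ij}(r)\,\mathbb E\,\partial_i\partial_ju.$$

(a) Only the covariances between $X^1$ and $X^2$ depend on $r$. Hence
$$\frac d{dr}\log\mathbb Ew=\sum_{s\in S^1,\,t\in S^2}K(s-t)\,\mu(F_s^1F_t^2).\tag{9}$$
By Lemma 7 with $G=0$, this is at most $C(1-r)^{-1/2}\sum_{J^1\times J^2}\kappa_{i-j}$ in absolute value. The two copies are independent at $r=0$ and equal at $r=1$. Integrate over $r$ and let $\eta\to0$.

(b) By mollification, assume that $f$ is smooth with bounded derivatives. Take $b^1=b|_\Lambda$ and $b^2=b|_{\Lambda^c}$. Let $(c_x)_{x\in\Lambda\cap\mathbb Z}$ satisfy $\sum c_x^2\le1$, and put
$$W_x=\sqrt r\,Y_x+\sqrt{1-r}\,Y_x^1,\qquad G=\sum_xc_xf(W_x).$$
The pair $(X^1,W)$ has the law of $(Z,Y)$. By (3),
$$|\nabla G|^2\le C\sum_xc_x^2f'(W_x)^2\le C,$$
whatever the length of $\Lambda$. Since $\operatorname{Cov}(W_x,X_t^2)=rg_x(t)$, interpolation gives
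$$\frac d{dr}\mu(G)=\sum_{s\in S^1,\,t\in S^2}K(s-t)\,\mu\big((G-\mu(G))F_s^1F_t^2\big)+\sum_x\sum_{t\in S^2}c_xg_x(t)\,\mu\big(f'(W_x)F_t^2\big).$$

For each $k$ there are at most $|k|$ pairs of integers $i\in\Lambda$, $j\notin\Lambda$ with $j-i=k$. By Lemma 7, the first term is at most $C(1-r)^{-1/2}\sum_k|k|\kappa_k$ in absolute value. By Lemma 5, the second is at most $C\sum_k|k|\sup_{I_k}g$. Both series converge.

Integrating over $r$ and letting $\eta\to0$ gives
$$\Big|\sum_xc_x\big(\mathbb E_bf(Y_x)-\mathbb E_{b|_\Lambda}f(Y_x)\big)\Big|\le C.$$
Take the supremum over $(c_x)$. ∎

## 5. The exchange theorem

Suppose that two barriers $b,b'$ agree on a bounded interval $\Lambda$. Let $b\diamond b'$ be the barrier equal to $b$ on $\Lambda$ and to its left, and equal to $b'$ to its right.

**Theorem 9.** Assume (H1). For every $\varepsilon>0$ there is $N(\varepsilon)$, depending only on $\varepsilon,K,L$, with the following property. If $b,b'$ agree on an interval $\Lambda$ of length at least $N(\varepsilon)$, then
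$$e^{-\varepsilon}\,\pi(b)\pi(b')\le\pi(b\diamond b')\,\pi(b'\diamond b)\le e^{\varepsilon}\,\pi(b)\pi(b').$$

*Proof.* By approximation, assume that the barriers are finite. After shortening $\Lambda$ by at most 2, assume that it is as in Proposition 8(b). It suffices to obtain the error $10\varepsilon$.

*Step 1: cutting a barrier at an integer $x$.* Let $\beta$ be any finite barrier. For an integer $M\ge1$ and $\lambda>0$ put
$$\beta^x=\beta-\lambda g_x,\qquad\beta^x_-=\beta^x|_{(-\infty,x-M)},\qquad\beta_+^x=\beta^x|_{[x+M,\infty)}.$$
These are again bounded above by $L$, so the constants of Sections 3 and 4 do not depend on $\lambda$. By Proposition 8(a) we can fix $M$ so that
$$|\Phi(\beta_-^x\vee\beta_+^x)-\Phi(\beta_-^x)-\Phi(\beta_+^x)|\le C\sum_{k>2M}k\kappa_k\le\varepsilon .$$

On $[x-M,x+M)$ we have $\beta^x\le L-\lambda g_*$, where $g_*=\min_{[-M,M]}g>0$. For $\lambda g_*>L$, Lemma 6(ii) and Markov's inequality give
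$$1\ge\frac{\pi(\beta^x)}{\pi(\beta_-^x\vee\beta_+^x)}\ge1-\frac{2MC}{\lambda g_*-L}.$$
Fix $\lambda$ so that the right side is at least $e^{-\varepsilon}$. Put $h_x(\beta)=\log\mathbb E_\beta e^{\lambda Y_x}$. By (4), $\Phi(\beta^x)=\Phi(\beta)+h_x(\beta)-\lambda^2q/2$. Hence, for all $\beta$ and $x$,
$$\big|\Phi(\beta)-\Phi(\beta_-^x)-\Phi(\beta_+^x)+h_x(\beta)-\lambda^2q/2\big|\le2\varepsilon.\tag{10}$$

*Step 2: choosing $x$.* The four barriers $b$, $b'$, $b\diamond b'$, $b'\diamond b$ have the same restriction to $\Lambda$. Let $f(y)=\exp(\lambda\min(y,y_0))$. By Lemma 6(iii), uniformly in $\beta$ and $x$,
$$0\le\mathbb E_\beta e^{\lambda Y_x}-\mathbb E_\beta f(Y_x)\le e^{-\lambda y_0}e^{2C\lambda+2\lambda^2q},\qquad\mathbb E_\beta e^{\lambda Y_x}\ge e^{-C\lambda}.$$
Sum the bound of Proposition 8(b) over the four barriers. There is then an integer $x\in\Lambda$ such that, for each of the four,
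$$\big|\mathbb E_\beta f(Y_x)-\mathbb E_{b|_\Lambda}f(Y_x)\big|\le C\lambda e^{\lambda y_0}|\Lambda|^{-1/2}.$$
Choose first $y_0$ and then the lower bound on $|\Lambda|$ large enough. The four numbers $h_x(\beta)$ then lie within $\varepsilon$ of one another.

*Step 3: cancellation.* Insert (10), at this $x$, into
$$\Phi(b)+\Phi(b')-\Phi(b\diamond b')-\Phi(b'\diamond b).$$
The barrier $b\diamond b'$ agrees with $b$ to the left of $x$ and with $b'$ to the right of $x$. The reverse holds for $b'\diamond b$. So all terms $\Phi(\beta^x_\pm)$ cancel, as do the constants. What remains is at most $8\varepsilon+2\varepsilon$ in absolute value. ∎

## 6. Exact asymptotics

### Proof of Theorem 1

Take $L=|\ell|+1$ and put $\varphi(T)=\log p_\ell(T)$. This function is finite and nonincreasing. Fix $\varepsilon>0$ and let $N=N(\varepsilon)$.

For $s,t\ge0$, apply Theorem 9 to $\ell|_{[-s,N]}$ and $\ell|_{[0,N+t]}$, which agree on $[0,N]$. By stationarity, the function $u(s)=\varphi(N+s)-\varphi(N)$ satisfies
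$$|u(s+t)-u(s)-u(t)|\le\varepsilon .$$

We conclude by Hyers's argument for almost additive functions. The function $u+\varepsilon$ is subadditive and locally bounded, so $\theta=-\lim\varphi(T)/T$ exists in $[0,\infty]$. Induction gives $|u(ks)/k-u(s)|\le\varepsilon$ for integers $k\ge1$. Letting $k\to\infty$ shows that $\theta<\infty$ and that $|u(s)+\theta s|\le\varepsilon$ for all $s\ge0$.

Thus $\varphi(T)+\theta T$ oscillates by at most $2\varepsilon$ on $[N,\infty)$. Since $\varepsilon$ is arbitrary, it converges to a finite limit $\log C_\ell$.

Finally, $K(t)\to0$, so the fraction of integers $n\in[0,T]$ with $Z_n<\ell$ converges in $L^2$ to $\mathbb P(Z_0<\ell)>0$. Hence $p_\ell(T)\to0$, which forces $\theta>0$. ∎

**Remarks.** By Lemma 6(i), $p_\ell(T)$ is continuous in $\ell$. It is therefore unchanged if the inequality in its definition is made strict.

Theorem 1 also holds for stationary Gaussian sequences with $\sum|nK(n)|<\infty$ and $\sum K(n)>0$. Indeed, $\sum_nK(n)(1-|t-n|)_+$ is a Lipschitz covariance that extends $K$ and satisfies (H1). The proof above then applies to barriers supported on $\mathbb Z$, with integer $N,s,t$.

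### Proof of Theorem 3

Let $\varphi=\log p_0$. Call a barrier $a$ a *left profile* if $\pi(a|_{(-\infty,0]})>0$ and $\sum_{n\ge0}\sup_{I_n}|a|<\infty$. Call a barrier $d$ a *right profile* if its support is $(-\infty,0]$ and it vanishes there except at finitely many points. In each application, $L$ is chosen to bound the profiles involved.

Let $[a,d]_\tau$ equal $a$ on $(-\infty,\tau/2)$ and $d(\cdot-\tau)$ on $[\tau/2,\infty)$.

**Claim.** $\Phi([a,d]_\tau)-\varphi(\tau)$ has a finite limit as $\tau\to\infty$.

Let $a^k$ equal $a$ on $(-\infty,k)$ and $0$ on $[k,\infty)$. Given $\varepsilon$, choose $k\ge N(\varepsilon)$ so large that $d=0$ on $(-\infty,-k]$ and, by Lemma 6(i),
$$|\Phi([a,d]_\tau)-\Phi([a^k,d]_\tau)|\le\varepsilon\qquad\text{for all }\tau\ge4k .$$
Put $\beta=d(\cdot-\tau)|_{[0,\infty)}$. Theorem 9, applied to $[a^k,d]_\tau$ and $0|_{[0,2k]}$ on $[k,2k]$, gives
$$\big|\Phi([a^k,d]_\tau)+\varphi(2k)-\Phi(a^k|_{(-\infty,2k]})-\Phi(\beta)\big|\le\varepsilon .$$
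Applied to $\beta$ and $0|_{[\tau-2k,\tau]}$ on $[\tau-2k,\tau-k]$, it gives
$$\big|\Phi(\beta)+\varphi(2k)-\varphi(\tau)-\Phi(d|_{[-2k,0]})\big|\le\varepsilon .$$
All terms are finite, by the positivity statement after (4). So for $\tau\ge4k$ the quantity in the claim is within $3\varepsilon$ of a number independent of $\tau$. This proves the claim.

*Part 1.* Let $a(t)=-e^{-Ht}$, $d=0|_{(-\infty,0]}$ and $\tau=\log T$. Then $E_T$ is the event associated with the barrier $a|_{(-\infty,\tau]}$. Since $B$ is continuous and $B_0=0$, this event has positive probability for small $T$, and hence for all $T$. So $a$ is a left profile.

The barriers $a|_{(-\infty,\tau]}$ and $[a,d]_\tau$ have the same support, and their distance in $\|\cdot\|$ tends to zero. By Lemma 6(i) and the claim, $\mathbb P(E_T)/p_0(\log T)$ has a limit in $(0,\infty)$. Theorem 1 now gives part 1.

*Parts 2 and 3.* Fix finitely many distinct times $t_i$ and levels $y_i$. Replacing $a(t_i)$ by $\max(a(t_i),y_i)$ gives another left profile. The same argument therefore shows that
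$$\mathbb P(Z_{t_i}\ge y_i\ \forall i\mid E_T)$$
converges. For $t_i\le0$, replacing $d(t_i)$ by $\max(0,y_i)$ shows in the same way that $\mathbb P(Z_{\tau+t_i}\ge y_i\ \forall i\mid E_T)$ converges.

By Lemma 6(ii) and stationarity, the conditional laws of $Z$ in $C(\mathbb R)$ and of $Z_{\tau+\cdot}$ in $C(-\infty,0]$ are tight. The limits just obtained determine their subsequential limits, so both families converge weakly.

Now $B_s=s^HZ_{\log s}$ and $T^{-H}B_{Ts}=s^HZ_{\tau+\log s}$. For either process, Lemma 6(ii) bounds the conditional expectation of the supremum norm on $[0,\delta]$ by $C\delta^H$, uniformly in $T$. So the convergence extends to $s=0$.

For positivity, fix $k\ge1$ and $\delta\in(0,1)$. By Lemma 6(i), the conditional probability that $Z\ge a+\delta$ on $[\tau-k,\tau]$ is at least $e^{-C(k+2)\delta}$. Hence the limit of $Z_{\tau+\cdot}$ is at least $\delta/2$ on $[-k,0]$ with at least this probability. Let $\delta\to0$, and then $k\to\infty$.

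*The examples.* For fractional Brownian motion,
$$K(t)=\tfrac12e^{-H|t|}+\tfrac12e^{H|t|}\big(1-(1-e^{-|t|})^{2H}\big).$$
Thus $0<K(t)\le\frac12e^{-H|t|}+e^{-(1-H)|t|}$, and (H1) holds. Molchan's theorem identifies $\theta_0=1-H$.

For $\int_0^tB^H_s\,ds$, the stationary covariance is a positive multiple of $K*e^{-(H+1)|\cdot|}$. For the Riemann–Liouville process $\int_0^t(t-s)^{H-1/2}dW_s$, with $H>0$ and $W$ a Brownian motion, it is
$$e^{-H|t|}\int_0^1(1-s)^{H-1/2}(e^{|t|}-s)^{H-1/2}\,ds=O(e^{-|t|/2}).$$
Both are positive and decay exponentially. ∎

### Proof of Corollary 4

Let $\mathcal G(t)$ be the probability that $Z$ has no zero in $[0,t]$. Under the stated hypotheses, Feng and Muirhead [6] prove that $\mathcal G$ is convex and differentiable, and that $-\log(-\mathcal G'(\mathcal L_R))-\log R$ converges in law to a standard Gumbel variable.

By Theorem 1, $\mathcal G(t)=2p_0(t)\sim2C_0e^{-\theta_0t}$. Convexity gives
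$$\frac{\mathcal G(t)-\mathcal G(t+h)}h\le-\mathcal G'(t)\le\frac{\mathcal G(t-h)-\mathcal G(t)}h .$$
Letting $t\to\infty$ and then $h\to0$ yields $-\mathcal G'(t)\sim2C_0\theta_0e^{-\theta_0t}$. The cited limit forces $\mathcal L_R\to\infty$ in probability, and substitution completes the proof. ∎

## 7. Sharpness: proof of Theorem 2

Section 3 and identity (9) used only (H0). Take $L=\ell+1$. Let $S^1$ be a finite subset of $[-T,0]$ containing all its integer points, let $S^2=-S^1$, and let $b^\sigma=\ell|_{S^\sigma}$. Put
$$A_R^\sigma=\sum_{t\in S^\sigma,\,|t|\le R}F_t^\sigma .$$
We show that there are $c>0$ and an integer $R_0$, independent of $T$ and $S^1$, such that
$$\mu(A_R^1A_R^2)\ge cR^2\qquad\text{for }R_0\le R\le T,\ r\le\tfrac12\text{ and small }\eta.\tag{11}$$

*First moments.* By Lemma 5, raising one $b_\alpha$ by 1 lowers $\Psi$ by at most $C$. So, given $\tilde X\ge b$, the variable $\tilde X_\alpha$ is nonnegative and is at least 1 with probability at least $e^{-C}$. By (7), $m_\alpha\ge c$ for small $\eta$.

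Sum $m_\alpha=\sum_\beta\Gamma_{\alpha\beta}\nu_\beta$ over $\alpha=(1,t)$ with $t$ an integer in $[-R/2,0]$. Separating the indices $\beta$ that occur in $A^1_{R/2}$ from the others, and using Lemma 5 for the latter, gives
$$cR\le C\mu(A^1_{R/2})+C\sum_j\kappa_j\min(|j|+1,R).$$
The last sum is $o(R)$. By symmetry, $\mu(A^\sigma_{R/2})\ge cR$ for $\sigma=1,2$ and large $R$.

*The product.* Put
$$h=\sum_{|n|\le R/2+1}g_n,\qquad V^\sigma=\sum_{|n|\le R/2+1}Y_n^\sigma,\qquad G^\sigma=\sum_{t\in S^\sigma}h(t)F_t^\sigma\ge A^\sigma_{R/2}.$$
Applying (5) once gives $\sqrt{1-r}\,\mu(G^\sigma)=\mu(V^\sigma)$. Applying it twice gives $(1-r)\mu(G^1G^2)=\mu(V^1V^2)$. By Brascamp–Lieb and (3),
$$(1-r)\,|\operatorname{Cov}_\mu(G^1,G^2)|=|\operatorname{Cov}_\mu(V^1,V^2)|\le CR .$$
Hence $\mu(G^1G^2)\ge cR^2-CR$.

Since $g$ is a Schwartz function, $h\le C$ and $\sum_n\sup_{I_n\setminus[-R,R]}h\le C$. Lemma 7 then gives $\mu(G^1G^2)\le C\mu(A_R^1A_R^2)+CR$. This proves (11).

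*Conclusion.* Let $\Delta_R=k(2R)-k(2R+2)\ge0$ for integers $R\ge1$. Since $k$ is nonincreasing,
$$K(s-t)\ge\sum_{R\ge1}\Delta_R\,\mathbf 1\{|s|\le R,\ |t|\le R\}.$$
So the derivative in (9) is nonnegative for all $r$, and for $r\le1/2$ it is at least $c\sum_{R_0\le R\le T}R^2\Delta_R$. Integrate over $r$, let $\eta\to0$, and let $S^1$ increase to a dense subset of $[-T,0]$. We obtain
$$\log\frac{p_\ell(2T)}{p_\ell(T)^2}\ge\frac c2\sum_{R_0\le R\le T}R^2\Delta_R .$$
Since $k(t)\to0$, we have $\sum_{R\ge1}R^2\Delta_R=\sum_{j\ge1}(2j-1)k(2j)=\infty$. The right side therefore tends to infinity with $T$. ∎
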